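\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{ex}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newcommand{\thmsurface}{Let $\G$ be a uniform group. For a suitable choice of the sign of the Hermitian form, $\G$ preserves a smooth complex surface $\Sigma\subset D^-$ which meets every negative line in exactly one point. The surface $\Sigma$ is contractible and is bounded in an affine chart of $\PP^3$. Its tangent lines have signature $(1,1)$, and $\G$ acts on it freely, properly and cocompactly.}

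\newcommand{\thmclass}{Every uniform group $\G$ is the fundamental group of a smooth projective surface $Y$ with ample canonical bundle, and $\G\backslash\AdS$ is a circle bundle over $Y$ whose fibres are time-like geodesics. If $\G$ is standard, then $Y$ is a ball quotient. The non-standard uniform groups are precisely the groups associated with extremal triples $(Y,B,S)$ by Theorem \ref{tconverse}.}

\newcommand{\thmconverse}{Let $(Y,B,S)$ be an extremal triple. Then $Y$ is a space-like surface with second fundamental form $S$. Its monodromy maps $\pi_1(Y)$ isomorphically onto a non-standard uniform group.}

\newcommand{\corall}{\begin{itemize}
\item[(i)] The geometric fibration conjecture holds for $\AdS$.
\item[(ii)] The Euler characteristic and the signature of a uniform group satisfy $0<3|\tau|\le\chi$. Equality holds if and only if the group is standard.
\item[(iii)] No cocompact lattice of $\mathrm U(2,1)$ embeds in $\mathrm O(4,2)$ as a Zariski dense subgroup acting properly discontinuously on $\AdS$.
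\item[(iv)] For each $V>0$, the uniform groups with $\mathrm{vol}(\G\backslash\AdS)\le V$ fall into finitely many isomorphism classes.
\end{itemize}}

\title{Flat cones over closed Lorentzian five-manifolds\\ and algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The time-like cone over a Lorentzian manifold is flat exactly when the base is anti-de Sitter. We classify the holonomy groups of these cones over closed manifolds of dimension five. The main result is that every closed anti-de Sitter five-manifold is, up to finite covers, a bundle of time-like geodesics over a smooth complex projective surface of general type. The surfaces which occur are the ball quotients and the surfaces that attain equality in a refinement of the Miyaoka--Yau inequality by a twisted symmetric differential. No complex structure is assumed: we recover it from the limit set of the holonomy group. As consequences we obtain, in this dimension, the geometric fibration conjecture, a topological characterisation of the standard quotients, and a finiteness theorem for bounded volume.
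\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Lorentzian manifold and let $(\widehat M=\R^+\times M,\ \widehat g=-dr^2+r^2g)$ be its time-like cone. Extending a theorem of Gallot \cite{Ga}, Alekseevsky, Cort\'es, Galaev and Leistner proved that a cone over a compact and complete pseudo-Riemannian manifold is indecomposable or flat \cite[Theorem 6.1]{ACGL}. This article is about the flat case, in which $M$ is \emph{anti-de Sitter}, i.e.\ has constant curvature $-1$. The holonomy algebra is then zero, and the problem is to determine the holonomy group. By \cite{Ze,MM} this group preserves no proper non-degenerate subspace.

Closed anti-de Sitter manifolds have odd dimension. In dimension three they are, up to finite covers, bundles of time-like geodesics over hyperbolic surfaces \cite{KR,GK}. We treat dimension five. Let
\[
\AdS=\{x\in\R^{4,2}\mid \la x,x\ra=-1\}/\pm1,\qquad G=\mathrm{SO}_0(4,2)/\pm1\ \cong\ \mathrm{PU}(2,2).
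\]
We call a torsion-free discrete subgroup $\G\subset G$ \emph{uniform} if it acts properly discontinuously and cocompactly on $\AdS$. Up to $\pm1$, it is the holonomy group of the cone over $\G\backslash\AdS$. Every closed anti-de Sitter five-manifold has a finite cover in common with such a quotient. This follows from Klingler's completeness theorem \cite{Kl}, the finiteness of levels \cite{KR,Ze} and Selberg's lemma.

A uniform group is \emph{standard} if a subgroup of finite index is conjugate in $\mathrm{PO}(4,2)$ into the image of $\mathrm U(2,1)$. These are Kulkarni's examples \cite{Ku}. Up to a finite cover, their cones are pseudo-K\"ahler and their bases are circle bundles over quotients of the complex ball. Zeghib \cite{Ze} conjectured that all closed anti-de Sitter manifolds of dimension at least five are standard; see also \cite[Section 2]{BBD}. The strongest general result is due to Kassel and Tholozan \cite{KT}: uniform groups are word hyperbolic and Anosov.

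The group $G$ acts on $\PP^3=\PP(\C^{2,2})$. We denote by $D^-$ the open set of negative points and call a projective line contained in $D^-$ \emph{negative}. Our main result shows that every uniform group comes from complex geometry.

\medskip\noindent{\bf Theorem \ref{tsurface}.} {\it\thmsurface}\medskip

The quotients $Y=\G\backslash\Sigma$ can be characterised in algebraic terms. Let $Y$ be a smooth projective surface with ample canonical bundle $K$, let $B$ be a holomorphic line bundle, and let $S$ be a non-zero holomorphic section of $\mathrm{Sym}^2T^*Y\otimes B^{-1}$. We call $(Y,B,S)$ an \emph{extremal triple} if
\begin{equation}\label{extremal}
\tfrac13K^2<K\cdot B<K^2\qquad\text{and}\qquad (3B-K)^2=8\,(3c_2-c_1^2).
\end{equation}
Under the first condition, the Bogomolov inequality for Higgs bundles \cite{Si} gives $(3B-K)^2\le 8(3c_2-c_1^2)$. So extremal triples are the equality cases of a refined Miyaoka--Yau inequality. They are uniformised by Simpson's method; space-like surfaces are defined in Section \ref{ssurf}.

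\medskip\noindent{\bf Theorem \ref{tconverse}.} {\it\thmconverse}\medskip

Together the two theorems give the classification.

\medskip\noindent{\bf Theorem \ref{tclass}.} {\it\thmclass}\medskip

We do not enumerate the extremal triples. Example \ref{example} shows that they exist, so the non-standard case cannot be dropped.

\medskip\noindent{\bf Corollary \ref{call}.} {\it\corall}\medskip

The conjecture in (i) is due to Tholozan. Here it says that $\G$ is the fundamental group of a closed aspherical manifold, over whose universal cover $\AdS$ fibres equivariantly by time-like geodesics. The cases known before are listed in \cite{KMT}. Statement (iii) answers, in dimension five, a question of \cite[Section 2]{BBD}.

We end with an outline of the proof of Theorem \ref{tsurface}. The limit set of $\G$ is a topological three-sphere $\La\subset\PP^3$, and it defines a continuous foliation of the conformal boundary of $\AdS$ by light rays. If $\G$ is not standard, a counting argument shows that most of its elements are far from conformal (Section \ref{sgrowth}). This forces the foliation to be shear-free in a weak sense (Section \ref{skerr}). For analytic foliations, Kerr's theorem \cite{Pe} would now provide a complex surface. For regular cycles there are the filling theorems of Wermer (see \cite{St}), Harvey--Lawson \cite{HL} and Dolbeault--Henkin \cite{DH}. These do not apply, since $\La$ is not known to be rectifiable. We borrow their moment conditions and use the transversality of $\La$ in place of regularity (Section \ref{sdiscs}). The surface $\Sigma$ is a complex counterpart of the maximal space-like submanifolds of \cite{SST}.

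\section{Space-like complex surfaces}\label{ssurf}

\subsection*{The Klein correspondence}

The Hermitian form of $\C^{2,2}$ divides $\PP^3$ into the sets $D^-$, $Q$ and $D^+$ of negative, null and positive points. A \emph{line} is a complex projective line in $\PP^3$. The space $\R^{4,2}$ is an $\mathrm{SU}(2,2)$-invariant real form of $\bigwedge^2\C^4$. We use the following classical identifications.
\begin{itemize}
\item The set $\Ein$ of null directions in $\R^{4,2}$ is the set of lines contained in $Q$.
\item The set of isotropic planes in $\R^{4,2}$ is $Q$. The null directions in the plane $w\in Q$ are the lines of $Q$ through $w$, and they form a circle. Two planes intersect non-trivially if and only if the corresponding points are orthogonal.
\item The symmetric space $\cD$ of $G$ is the set of negative planes in $\R^{4,2}$ and also the set of negative lines. Let $e_0,\dots,e_3$ be an orthonormal basis of determinant one with $e_0,e_3$ negative. Then the line through $e_0$ and $e_3$ corresponds to the plane
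\begin{equation}\label{plane}
\{z\,e_0\wedge e_3+\bar z\,e_1\wedge e_2\mid z\in\C\}.
\end{equation}
The negative planes are the time-like geodesics of $\AdS$.
\item The conjugates of the image of $\mathrm U(2,1)$ are the stabilisers of the points of $D^\pm$.
\end{itemize}
Changing the sign of the Hermitian form exchanges $D^+$ and $D^-$ and does not affect the action of $G$ on $\AdS$.

\subsection*{The second fundamental form}

\begin{de}
A \emph{space-like surface} is a compact connected complex surface $Y$, together with a homomorphism $\pi_1(Y)\to G$ (the monodromy) and an equivariant holomorphic immersion $\widetilde Y\to D^-$ all of whose tangent lines have signature $(1,1)$.
\end{de}

Over $\widetilde Y$ we have an orthogonal decomposition $\C^4=L\oplus E\oplus N$, where $L$ is the point and $L\oplus E$ is the tangent plane. The summand $E$ is positive, and $L,N$ are negative. As successive quotients of a holomorphic flag, they are holomorphic bundles. We give them the positive metrics $\pm\la\cdot,\cdot\ra$. Then $TY=\mathrm{Hom}(L,E)$ and $K=L^3N$. The second fundamental form is a holomorphic section $S$ of $\mathrm{Sym}^2T^*Y\otimes B^{-1}$, where $B=LN^{-1}$.

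Take an orthonormal frame with $e_0\in L$, $e_1,e_2\in E$ and $e_3\in N$. Its derivative along a tangent vector $v=(v_1,v_2)$ is, modulo terms preserving the three summands,
\begin{equation}\label{frame}
de_0=\sum v_je_j,\qquad de_j=\bar v_je_0+s_je_3,\qquad de_3=\sum\bar s_je_j,\qquad s=Sv .
\end{equation}
Let $\omega$ and $\eta$ be the $(1,1)$-forms associated with $|v|^2$ and $|Sv|^2$. By (\ref{frame}), a non-vanishing local holomorphic section $\sigma$ of $L^aN^b$ satisfies
\begin{equation}\label{curv}
\ddb\log|\sigma|^2=-a\,\omega+b\,\eta .
\end{equation}
Thus $\omega$ and $\eta$ are closed. The surface $Y$ is projective, because $L^4$ descends to a positive line bundle. Put $\ell=[\omega]/2\pi$ and $\nu=[\eta]/2\pi$. The flatness of $\C^4$ gives
\[
K=3\ell-\nu,\qquad B=\ell+\nu,\qquad c_2=3\ell^2-2\ell\nu+\nu^2 ,
\]
and therefore
\begin{equation}\label{chern}
3B-K=4\nu,\qquad 3c_2-c_1^2=2\nu^2,\qquad c_1^2-2c_2=\tfrac12(3\ell+\nu)(K-B).
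\end{equation}
The determinant $\det S$ is a holomorphic section of $K^2B^{-2}=(LN)^4$, and $\eta^2=|\det S|^2\omega^2$.

\begin{lem}\label{lbound}
If $S=0$ or $K\cdot B\neq K^2$, then $|\det S|<1$ everywhere.
\end{lem}

\begin{proof}
We may assume $\det S\not\equiv0$. Put $u=\log|\det S|$, and let $\Delta$ be the trace of $\ddb$ with respect to $\omega$. By (\ref{curv}),
\[
\Delta u=2(|S|^2-2)\ \ge\ 4(e^u-1)\ \ge\ 4u
\]
wherever $u$ is finite. Hence $\max u\le0$. If $\max u=0$, then $u\equiv0$ by the strong maximum principle. In that case $K^2B^{-2}$ is trivial, contrary to the assumption.
\end{proof}

\begin{lem}\label{lgeography}
If $S\ne0$ and $K\cdot B\neq K^2$, then $2c_2<c_1^2<3c_2$.
\end{lem}

\begin{proof}
It suffices to show that $\det S\not\equiv 0$. Indeed, then $\nu^2>0$ and $2(K-B)$ is a non-zero effective divisor. As $3\ell+\nu$ is a K\"ahler class, (\ref{chern}) gives both inequalities.

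Suppose that $\det S\equiv0$. Where $S\ne0$ the surface is developable. So it has a local parametrisation $z(t,s)=\alpha(t)+s\beta(t)\in\C^4$ whose tangent plane is the kernel of a covector $n(t)$ independent of $s$.

Fix a ruling, and let $m$ be a unit vector of the tangent plane orthogonal to it. Modulo the ruling, $\p_tz=h(s)m$ with $h$ holomorphic. The covector $n'$ vanishes on the ruling, so $n(\p_t^2z)=-h(s)\,n'(m)$. The component of $\p_t$ orthogonal to $\p_s$ has length $|h|/|z|$, where $|z|^2=-\la z,z\ra$. Hence $|S|=\mathrm{const}\cdot|z|/|h|$ along the ruling. Since the rulings are tangent to the kernel of $\eta$, we obtain
\[
\ddb\log|S|^2\wedge\eta=-\omega\wedge\eta\qquad\text{where }S\neq0 .
\]
For $\varepsilon>0$, the form $\ddb\log(|S|^2+\varepsilon)\wedge\eta$ has integral zero. It is bounded independently of $\varepsilon$, because $\eta=O(|S|^2)$. Dominated convergence gives $\int\omega\wedge\eta=0$, and so $S=0$.
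\end{proof}

\subsection*{The associated circle bundle}

The next construction is modelled on the three-dimensional one of Alessandrini and Li \cite{AL}.

\begin{prop}\label{pfibration}
Let $Y$ be a space-like surface with $|\det S|<1$. Then its monodromy is an isomorphism onto a uniform group $\G$, and $\widetilde Y$ is contractible. The time-like geodesics corresponding to the lines $\PP(L\oplus N)$ are the fibres of an equivariant fibration $\AdS\to\widetilde Y$. The volume of $\G\backslash\AdS$ is a universal positive multiple of $\ell^2+\nu^2$.
\end{prop}

\begin{proof}
These geodesics form a circle bundle $P\to\widetilde Y$ with a tautological equivariant map $P\to\AdS$. Differentiate the vector in (\ref{plane}), with $|z|=1$, along $v$. By (\ref{frame}), the component of the derivative in $e_0\wedge E$ is the complex conjugate of
\[
(\bar zS+zJ)v,\qquad J(v_1,v_2)=(-v_2,v_1).
\]
This component determines the part of the derivative normal to the geodesic. Since $S$ is symmetric, $\det(\bar zS+zJ)=\bar z^2\det S+z^2\neq0$. So $P\to\AdS$ is a local diffeomorphism. Its Jacobian is a constant multiple of $|\bar z^2\det S+z^2|^2$, whose mean over the circle is $1+|\det S|^2$.

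The closed anti-de Sitter manifold $\pi_1(Y)\backslash P$ is complete \cite{Kl}. Hence $P\to\AdS$ is a covering. Each fibre of $P$ is mapped bijectively onto a deformation retract of $\AdS$. Therefore the covering is a diffeomorphism and $\widetilde Y$ is contractible. In particular $\pi_1(Y)$ is torsion-free. The volume formula follows by integrating the Jacobian.
\end{proof}

\section{Examples of flat cones}

\begin{theo}\label{tconverse}\thmconverse\end{theo}

\begin{proof}
Consider the system of Hodge bundles $\mathcal E=\mathcal O\oplus TY\oplus B^{-1}$ with Higgs field
\[
\vartheta_v(f,u,b)=(0,fv,S(v,u)).
\]
It is integrable because $S$ is symmetric. With respect to $K$, the slope of $\mathcal E$ is $-(K^2+K\cdot B)/4$. The bundle $TY$ is semistable by Yau's theorem \cite{Ya}. By (\ref{extremal}), the slopes $-K^2/2$ of $TY$ and $-K\cdot B$ of $B^{-1}$ are smaller than that of $\mathcal E$. So no subsheaf of $TY\oplus B^{-1}$ destabilises $\mathcal E$. Every other $\vartheta$-invariant subsheaf has rank four, since $S\ne0$. Thus $\mathcal E$ is stable. Moreover,
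\[
3\big(8c_2(\mathcal E)-3c_1(\mathcal E)^2\big)=8(3c_2-c_1^2)-(3B-K)^2=0 .
\]

By Simpson's theorem \cite[Theorem 1, Proposition 3.4 and Section 8]{Si}, a stable system of Hodge bundles with vanishing discriminant has a Hermitian metric with the following properties. The summands are orthogonal, and $\nabla+\vartheta+\vartheta^*$ is projectively flat, where $\nabla$ is the Chern connection. This connection preserves the Hermitian form with signs $-,+,-$ on the summands. We obtain a flat $\PP^3$-bundle with structure group $G$. The summand $\mathcal O$ defines an equivariant holomorphic map $\widetilde Y\to D^-$. Its derivative and its second fundamental form are the two components of $\vartheta$. So $Y$ is a space-like surface with second fundamental form $S$.

By Lemma \ref{lbound} and Proposition \ref{pfibration}, the monodromy is an isomorphism onto a uniform group. If this group were standard, a finite cover of $Y$ would be homotopy equivalent to a ball quotient, and $\chi(Y)=3|\tau(Y)|$. Since $3\tau=c_1^2-2c_2$, this contradicts Lemma \ref{lgeography}.
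\end{proof}

The following example uses Naruki's configuration of four conics \cite{Na}. It is the preimage, under $(x_j)\mapsto(x_j^4)$, of a conic inscribed in the coordinate triangle. The latter configuration is known from ball quotients \cite{HV} and from Appell's system $F_4$, which suggested the symmetric differential; compare \cite{SY}.

\begin{ex}\label{example}
Put $q_0=x_1^2+x_2^2+x_3^2$ and $q_j=q_0-2x_j^2$ for $j=1,2,3$. There is a smooth finite cover $\pi:Y\to\PP^2$, ramified to order three along the conics $q_j=0$, which carries an extremal triple with $B=\pi^*\mathcal O(1)$.
\end{ex}

\begin{proof}
Any two of the conics are tangent at two points, and their union has no other singularities. We have $q_0q_1+q_2q_3=4x_2^2x_3^2$.

Let $F\subset\mathrm U(2)$ be the product of the binary tetrahedral group and the cube roots of unity. It is a reflection group of order $72$. By Klein's tetrahedral identity, it has basic invariants $r,t$ of degrees $12,6$ such that $(r,t):\C^2\to\C^2$ is ramified to order three along $r(r-4t^2)=0$. Define a multivalued map $y(x)\in\C^2$ by $r(y)=q_0q_1$ and $t(y)=x_2x_3$. It is homogeneous of degree $1/3$. So the components of $q_j^{1/3}y/x_1$, $0\le j\le3$, are algebraic functions on $\PP^2$, unramified off the conics. Let $Y$ be the normal Galois cover defined by these functions and by those obtained from them by permuting $x_1,x_2,x_3$. Its ramification order along each conic is three.

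At a common zero of $q_0q_1$ and $q_2q_3$, the functions $q_0q_1$ and $x_2x_3$ are local coordinates in an affine chart, and some $q_j$ is non-zero. There $Y$ locally covers $\C^2\to\C^2/F$ without further ramification along curves, so it is locally isomorphic to it. By symmetry this holds at all twelve points of tangency. Hence $Y$ is smooth.

Numerically $K=(-3+\frac23\cdot8)B=\frac73B$, so $K$ is ample. The complement of the conics has Euler characteristic $7$, and each conic contains six points of tangency. With $d=\deg\pi$ we get
\[
c_1^2=\tfrac{49}9d,\qquad c_2=\big(7-\tfrac{16}3+\tfrac{12}{72}\big)d=\tfrac{11}6d,\qquad (3B-K)^2=\tfrac49d .
\]
Thus (\ref{extremal}) holds.

It remains to find $S$. Write $(r_1,r_2,r_3)=x\times dx$ and
\[
\sigma=x_1^3r_2r_3+x_2^3r_3r_1+x_3^3r_1r_2\ \in\ H^0(\PP^2,\mathrm{Sym}^2T^*\PP^2\otimes\mathcal O(7)).
\]
From $\sum x_jr_j=0$ we get $2x_1x_2x_3\,\sigma=\sum_{\rm cyclic}x_1^2r_1^2(x_1^4-x_2^4-x_3^4)$. At the points of $q_0=0$ this gives
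\[
\sigma=x_1x_2x_3\sum r_j^2=-\tfrac14x_1x_2x_3\,dq_0^2 .
\]
The substitutions $x_j\mapsto ix_j$ give analogous formulas on the other conics. If $q=w^3$, then $dq^2/q=9w\,dw^2$. So $S=\pi^*(\sigma/q_0q_1q_2q_3)$ is holomorphic outside a finite set, and hence everywhere.
\end{proof}

\section{The limit set}

From now on $\G$ is a uniform group with word length $|\cdot|$. The letters $C$ and $\varepsilon$ denote positive constants which may change from line to line.

Write $\R^{4,2}=\R^4\oplus\R^2$ with the form $|y|^2-|y'|^2$. Isotropic planes are graphs of linear isometric embeddings $A:\R^2\to\R^4$. Every $\gamma\in G$ has a Cartan decomposition $\gamma=kak'$. Here $k,k'$ preserve the splitting, and $a$ multiplies $y_j\pm y_j'$ by $e^{\pm\lambda_j}$ for $j=1,2$ and fixes $y_3,y_4$, with $\lambda_1\ge\lambda_2\ge0$. If $\lambda_2(\gamma)>0$, let $U(\gamma)\in Q$ be the image under $k$ of the plane expanded by $a$.

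\begin{theo}[Kassel--Tholozan \cite{KT}, using \cite{KLP}; see also \cite{BPS}]\label{tKT}
The group $\G$ is word hyperbolic, and $\lambda_2(\gamma)\ge\varepsilon|\gamma|-C$. The map $U$ extends continuously to the Gromov boundary $\p\G$. It maps $\p\G$ equivariantly and homeomorphically onto a set $\La\subset Q$, no two distinct points of which are orthogonal.
\end{theo}

For the next two lemmas compare \cite{Ze}.

\begin{lem}\label{lxi}
Every line $l\in\Ein$ meets $\La$ in exactly one point $\xi(l)$. The map $\xi:\Ein\to\La$ is continuous and equivariant, and $\La$ is homeomorphic to $S^3$. For $w\in Q\setminus\La$, the set $\La_w=\La\cap w^\perp$ is a topological circle.
\end{lem}

\begin{proof}
A null direction $l$ is a limit of points $\gamma_nx_n\in\AdS$ with $x_n$ bounded and $|\gamma_n|\to\infty$. Write $\gamma_n=k_na_nk_n'$ and $k'_nx_n=(y,y')$. Since $|y'|^2=1+|y|^2$, the vector $(y_1+y_1',y_2+y_2')$ stays away from zero. So the component of $\gamma_nx_n$ in $U(\gamma_n)$ tends to infinity, while the other components stay bounded. Hence $l$ lies in a limit of the planes $U(\gamma_n)$.

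Two points of a line in $Q$ are orthogonal. This gives uniqueness, and continuity follows by compactness. It also follows that $A\mapsto A(1,0)$ is a continuous bijection $\La\to S^3$. Finally, $\xi$ maps the circle of lines of $Q$ through $w$ bijectively onto $\La_w$.
\end{proof}

By \cite{BM}, $\G$ is therefore a Poincar\'e duality group of dimension four. It is orientable, because the connected group $G$ fixes the non-zero class $[\La]\in H_3(Q;\R)$.

\begin{lem}\label{ldense}
If $\G$ is not standard, then it is Zariski dense.
\end{lem}

\begin{proof}
Let $\G'$ be a torsion-free subgroup of finite index in the preimage of $\G$ in $\mathrm{SO}_0(4,2)$. It preserves no proper non-degenerate subspace of $\R^{4,2}$ \cite{MM}. Suppose that it preserves a non-zero isotropic subspace $I$. Then $\xi(\PP(I))$ is an invariant point or circle in $\La$, which contradicts the minimality of the action on $\p\G$. So every such $\G'$ is irreducible, and so is the identity component of its Zariski closure. By \cite{DL}, a proper connected irreducible subgroup of $\mathrm{SO}_0(4,2)$ is conjugate into $\mathrm U(2,1)$.
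\end{proof}

\emph{In the rest of this section and in Sections \ref{sgrowth}--\ref{sdiscs} we assume that $\G$ is Zariski dense.} Then $\G$ contains a loxodromic element \cite{BL}, i.e.\ one whose four eigenvalues on $\C^4$ have distinct moduli. Along its powers, $\lambda_1-\lambda_2$ is unbounded.

\begin{lem}\label{lunique}
A holomorphic function on a connected open subset of $\PP^3$ which meets $\La$ is zero if it vanishes on $\La$.
\end{lem}

\begin{proof}
By minimality, the domain of the function $f$ contains the attracting fixed point of a loxodromic element $\gamma\in\G$. In an affine chart which contains all of $\La$ except the repelling point, $\gamma$ is a diagonal linear contraction. Group the Taylor series as $f=\sum f_\kappa$, where the polynomial $f_\kappa$ satisfies $f_\kappa\circ\gamma=\kappa f_\kappa$. For $y\in\La$ in the chart and all large $n$ we have $\sum\kappa^nf_\kappa(y)=0$. Considering the largest $|\kappa|$ with $f_\kappa(y)\neq0$, we see that all $f_\kappa(y)$ vanish. The Zariski closure of $\La$ in $\PP^3$ is $G$-invariant, so it is $\PP^3$. Hence all $f_\kappa$ are zero.
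\end{proof}

\section{Growth of the holonomy group}\label{sgrowth}

Put $\delta=\lambda_1-\lambda_2$ and $\mu=\frac12(\lambda_1+\lambda_2)$. Both are Lipschitz functions for the word metric. The first estimate below is a Jacobian bound of the kind used in \cite{PSW}. The second says that $\delta$ is large for most of the elements which contribute to the first.

\begin{prop}\label{pgrowth}
As $R\to\infty$,
\[
\sum_{\lambda_2(\gamma)\le R}e^{-\delta(\gamma)}=O(e^{4R}),\qquad \sum_{\lambda_2(\gamma)\le R}e^{-2\delta(\gamma)}=o(e^{4R}).
\]
\end{prop}

\begin{proof}
The set $H_r=\{|y|\le r\}\subset\AdS$ has volume $\mathrm{const}\cdot r^4$. Let $\gamma=kak'$. The part of $H_1$ on which $|y_1+y_1'|\le e^{-\delta}$ has volume at least $\varepsilon e^{-\delta}$, and $a$ maps it into $H_{Ce^{\lambda_2}}$. Thus $\mathrm{vol}(\gamma H_1\cap H_{Ce^R})\ge\varepsilon e^{-\delta(\gamma)}$ if $\lambda_2(\gamma)\le R$. By properness the sets $\gamma H_1$ have bounded overlap. This proves the first estimate.

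An element with $\mu\le R$ and $j\le\delta<j+1$ has $\lambda_2\le R-j/2$. So there are at most $Ce^{4R-j}$ of them, and
\begin{equation}\label{tail}
\#\{\gamma\mid\mu(\gamma)\le R,\ \delta(\gamma)\ge D\}\le Ce^{4R-D}\qquad(R,D\ge0).
\end{equation}
Let $N(R)=\#\{\mu\le R\}$. For every $D$, the second sum is at most $N(R+D)+Ce^{4R-D}$. It therefore suffices to prove $N(R)=o(e^{4R})$. We need the following lemma.

\begin{lem}\label{ladd}
If $|\alpha g\beta|\ge|\alpha|+|g|+|\beta|-r$, then, with $C$ depending only on $r$,
\[
|\mu(\alpha g\beta)-\mu(\alpha)-\mu(g)-\mu(\beta)|\le C,\qquad \delta(\alpha g\beta)\ge\delta(g)-\delta(\alpha)-\delta(\beta)-C .
\]
\end{lem}

\begin{proof}
The number $e^{2\mu}$ is the operator norm on $\bigwedge^2\R^{4,2}$, so $\mu$ is subadditive. For the lower bound it suffices to treat two factors. If it failed for sequences $\alpha_n,\beta_n$, we could assume that $\alpha_n^{-1}$ and $\beta_n$ converge to points of $\p\G$. These points are distinct, since the Gromov products are bounded. Along a subsequence, the normalised operators converge to operators of rank one. Their product is non-zero, because two disjoint isotropic planes of $\R^{4,2}$ are paired non-degenerately. This is a contradiction.

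The second inequality follows from the first, from $\delta=2(\mu-\lambda_2)=2(\lambda_1-\mu)$, and from the singular value inequality $\lambda_2(\alpha g\beta)\le\lambda_1(\alpha)+\lambda_2(g)+\lambda_1(\beta)$.
\end{proof}

Fix $D$. Constants without the subscript $D$ will not depend on it. For each $\gamma$ choose a word geodesic $\gamma_0=1,\dots,\gamma_{|\gamma|}=\gamma$. Call an index $j\in[0,|\gamma|]$ \emph{good} if $\delta(\gamma_j)\le D$, and \emph{bad} otherwise. Call $i$ \emph{regular} if, in every interval of indices containing $i$, more than half of the indices are good. The irregular indices are covered by intervals which are at least half bad, and there is a subcover of multiplicity at most two. So there are at most four times as many irregular indices as bad ones.

We count pairs $(\gamma,i)$ with $\mu(\gamma)\le R$. Since $|\gamma|\ge\varepsilon\mu(\gamma)$, their total number is at least $\varepsilon R\,(N(R)-N(R/2))$. A bad pair gives a factorisation $\gamma=\alpha\beta$ with $\delta(\alpha)>D$ and $\mu(\alpha)+\mu(\beta)\le R+C$. Summing (\ref{tail}) over the integer part of $\mu(\alpha)$, we find at most $CRe^{4R-D}$ bad pairs. We claim that there are at most $C_De^{4R}$ regular pairs. Granting this,
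\[
\varepsilon R\,N(R)\le CRe^{2R}+CRe^{4R-D}+C_De^{4R}.
\]
Hence $\limsup e^{-4R}N(R)\le Ce^{-D}$ for every $D$, as required.

To prove the claim, fix $g\in\G$ with $\delta(g)$ large compared with $D$. There is a constant $r$ such that for any $\alpha,\beta\in\G$ some $f$ with $|f|\le r$ satisfies $|\alpha f\beta|\ge|\alpha|+|\beta|$; see \cite[Lemma 2.4]{Go}. So to a regular pair $(\gamma,i)$ we can assign $g'=fgf'$, with $|f|,|f'|\le r$, such that
\[
\gamma'=\gamma_i\,g'\,\gamma_i^{-1}\gamma\qquad\text{satisfies}\qquad|\gamma'|\ge|\gamma|+m-2r,\quad m=|g'| .
\]
We may assume $m\ge2r$. Note that $\mu(\gamma')\le R+C_D$. Put $\gamma'_j=\gamma'$ for $j>|\gamma'|$. By hyperbolicity, $\gamma'_j$ is within distance $C$ of $\gamma_j$ for $j\le i$, and $\gamma'_{j+m}$ is within distance $C$ of $\gamma_ig'\gamma_i^{-1}\gamma_j$ for $j\ge i$. The index $i$ is good. If $j\ge i$ is also good, Lemma \ref{ladd} gives $\delta(\gamma_i^{-1}\gamma_j)\le2D+C$. Applying the lemma again, we obtain
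\begin{equation}\label{sides}
\begin{aligned}
\delta(\gamma'_j)&\le D+C&&\text{for good }j\le i,\\
\delta(\gamma'_{j+m})&\ge\delta(g)-3D-C>D+C&&\text{for good }j\ge i .
\end{aligned}
\end{equation}

Suppose that regular pairs $(\gamma,i)$ and $(\tilde\gamma,\tilde\imath)$ give the same $(\gamma',g')$, with $\tilde\imath\ge i+m$. Then $\tilde\imath-m\le|\gamma|$. Apply (\ref{sides}) on the interval $[i+m,\tilde\imath]$. By the first pair, $\delta(\gamma'_j)>D+C$ for more than half of its indices. By the second pair, $\delta(\gamma_j')\le D+C$ for more than half of them. This is impossible.

So $(\gamma',g')$ leaves at most $m$ possibilities for $i$. Each of these leaves boundedly many possibilities for $\gamma_i$, and these data determine $\gamma$. The number of regular pairs is thus at most $C_DN(R+C_D)\le C_De^{4R}$.
\end{proof}

\section{The Kerr equation}\label{skerr}

The map $\xi$ is a continuous section of the smooth $\PP^1$-bundle $\{(l,w)\in\Ein\times Q\mid w\in l\}\to\Ein$. So it is a uniform limit of smooth sections. A smooth section is shear-free if it pulls back holomorphic three-forms on $\PP^3$ to zero. We prove a weak version of this for $\xi$.

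\begin{prop}\label{pkerr}
Let $\xi_n$ be smooth sections over an open subset of $\Ein$ which converge locally uniformly to $\xi$. Let $\Omega$ be a holomorphic three-form defined near the image of this subset. Then $\xi_n^*\Omega\to0$ in the sense of distributions.
\end{prop}

\subsection*{Integration over the limit set}

In terms of the columns of $A$, the form $\theta=A_2\cdot dA_1$ is a contact form on $Q$. A line of $Q$ consists of those $A$ which take a prescribed value on a fixed unit vector. So $\ker\theta$ is spanned by the tangents to these lines, and it is the complex tangent bundle of $Q$. As in Rumin's complex \cite{Ru}, we only integrate forms divisible by $\theta$.

\begin{lem}\label{lcurrent}
There is a linear functional $\cT$ on the continuous three-forms $\varphi=\theta\wedge\alpha$ defined near $\La$ in $Q$ such that:
\begin{itemize}
\item[(i)] $|\cT(\varphi)|\le C\max_\La|\varphi|$;
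\item[(ii)] if $\varphi$ is smooth and closed, then $\cT(\varphi)$ is the value of its class on $[\La]$;
\item[(iii)] $\cT(\varphi)=0$ if $\varphi$ is the restriction of a form of type $(3,0)$.
\end{itemize}
\end{lem}

\begin{proof}
We regard $U$ and $\lambda_j$ as functions on $\cD$. A negative plane is the graph of a contraction $P:\R^2\to\R^4$ with singular values $t_j=\tanh\lambda_j$, and $U=P(P^tP)^{-1/2}$. At a diagonal $P$,
\[
dU_{kj}=\frac{dP_{kj}}{t_j}\quad(k=3,4),\qquad U^*\theta=dU_{21}=\frac{dP_{21}-dP_{12}}{t_1+t_2}.
\]
The invariant metric is $\mathrm{tr}\big((1-PP^t)^{-1}dP\,(1-P^tP)^{-1}dP^t\big)$. So for $\lambda_2\ge1$ we have
\[
|dU_{kj}|\le Ce^{-\lambda_j},\qquad|U^*\theta|\le Ce^{-\lambda_1-\lambda_2}.
\]
If $\theta\wedge\alpha$ comes from a $(3,0)$-form, then $\alpha$ vanishes on the tangent to the line $A_1=\mathrm{const}$. So it has no term $dA_{32}\wedge dA_{42}$. Consequently,
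\begin{equation}\label{pullback}
|U^*\varphi|\le C|\varphi|\,e^{-4\lambda_2-\delta}\ \text{ in general},\qquad |U^*\varphi|\le C|\varphi|\,e^{-4\lambda_2-2\delta}\ \text{ in case (iii)}.
\end{equation}

Let $X$ be a Rips complex of $\G$ with large parameter. By \cite{BM}, $X\cup\p\G$ is compact and contractible, and the connecting map $\check H^3(\p\G)\to H^4_c(X)$ is an isomorphism. The fundamental class of $\G$ is represented by a $\G$-invariant locally finite simplicial four-cycle $Z$, and evaluation on $Z$ is an isomorphism on $H^4_c(X)$. We normalise $Z$ so that the composition of these maps is evaluation on $[\La]$.

Extend the orbit map $\G\to\cD$ to $X$ by Riemannian centres of mass. The extension is equivariant and smooth on each simplex, with uniformly bounded derivative. Its composition $f$ with $U$ is defined outside a compact set, and it extends continuously by the homeomorphism $\p\G\to\La$.

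Let $Z_R$ be the finite part of $Z$ formed by the simplices which have a vertex with $\lambda_2\le R$. Put
\[
\cT_R(\varphi)=\int_{\p Z_R}f^*\varphi .
\]
The cycle $\p Z_R$ has bounded coefficients, and its vertices satisfy $|\lambda_2-R|\le C$. Its image under $f$ lies in any given neighbourhood of $\La$ once $R$ is large. By (\ref{pullback}) and Proposition \ref{pgrowth}, the functionals $\cT_R$ are uniformly bounded, and $\cT_R(\varphi)\to0$ in case (iii). Let $\cT$ be a weak limit of a subsequence. Then (i) and (iii) hold.

If $\varphi$ is closed, $f^*\varphi$ defines a cocycle near infinity. Extend it to a cochain on $X$. Its coboundary represents the image of $[\varphi]$ under the connecting map, and its value on $Z$ is $\cT_R(\varphi)$ for large $R$. This proves (ii).
\end{proof}

\subsection*{Minkowski coordinates}

Write vectors of $\C^4$ as $(a,b)\in\C^2\oplus\C^2$, so that
\[
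\la(a,b),(a',b')\ra=i(b'^*a-a'^*b).
\]
The line $\{a=Zb\}$ is negative if and only if $(Z-Z^*)/2i$ is positive definite. It lies in $Q$ if and only if
\begin{equation}\label{mink}
Z=\begin{pmatrix}u&\bar c\\ c&v\end{pmatrix},\qquad u,v\in\R,\quad c\in\C .
\end{equation}
These are local coordinates on $\Ein$. We use the affine chart $b=(1,\zeta)$ of $\PP^3$ and put $\Omega_0=da_2\wedge da_1\wedge d\zeta$.

The lines (\ref{mink}) with $v=0$ foliate the part of $Q$ in this chart. So $(u,c,\zeta)$ are coordinates on that part, with $a=(u+\bar c\zeta,c)$. The point at infinity of the line $(u,c)$ is $w_c=(\bar c,0,0,1)$. The points $w_c$ lie on one line of $Q$, so $w_c\in\La$ for at most one value $c_*$. By Lemma \ref{lxi}, over the set $O=\{(u,c)\mid c\neq c_*\}$ the limit set is the graph of a continuous function $\zeta(u,c)$.

\begin{proof}[Proof of Proposition \ref{pkerr}]
Let $p,q$ be polynomials in $\zeta$ with $q'=\zeta p'$, and let $h\in C_c^\infty(O)$. The union of the lines over the support of $h$ is compact and meets $\La$ only inside the chart. So forms with the factor $h$, or one of its derivatives, extend by zero to a neighbourhood of $\La$.

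On $Q$ we have $\Omega_0=dc\wedge(du+\zeta\,d\bar c)\wedge d\zeta$. With $\upsilon=du\wedge dc\wedge d\bar c$ this gives
\begin{equation}\label{parts}
d\big(hp\,dc\wedge du+hq\,dc\wedge d\bar c\big)=hp'\,\Omega_0+(q\,\p_uh-p\,\p_{\bar c}h)\,\upsilon .
\end{equation}
The form $\upsilon$ is divisible by $\theta$, because $\theta$ vanishes on the lines. By Lemma \ref{lcurrent}(i), $k\mapsto\cT(k\upsilon)$ is a measure on the graph. If $k$ depends only on $(u,c)$, then $k\upsilon$ is closed, and $\cT(k\upsilon)=\pm\int_Ok\upsilon$ by (ii). So this measure is a non-zero multiple of Lebesgue measure in $(u,c)$.

Now apply $\cT$ to (\ref{parts}). The left-hand side gives zero by (ii), and the first term on the right gives zero by (iii). Therefore
\begin{equation}\label{burgers}
\p_{\bar c}\,p(\zeta)=\p_u\,q(\zeta)
\end{equation}
in the sense of distributions. The translations of $v$ belong to $G$, so the same argument applies on each hyperplane $v=\mathrm{const}$. Thus the coordinate $\zeta(u,v,c)$ of $\xi$ satisfies (\ref{burgers}) wherever it is finite.

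The assertion is local, and we may choose the coordinates so that $\zeta$ has a finite value $\zeta_0$ at a given point. Let $\zeta_n$ be the coordinate of $\xi_n$. Then
\begin{equation}\label{pull0}
\begin{gathered}
\xi_n^*\Omega_0=(dc+\zeta_ndv)\wedge(du+\zeta_nd\bar c)\wedge(F_n\,d\bar c+F_n'\,dv),\\
F_n=\p_{\bar c}\zeta_n-\zeta_n\p_u\zeta_n,\qquad F'_n=\p_v\zeta_n-\zeta_n\p_c\zeta_n .
\end{gathered}
\end{equation}
By (\ref{burgers}), $p'(\zeta_n)F_n=\p_{\bar c}p(\zeta_n)-\p_uq(\zeta_n)\to0$ for every polynomial $p$. Near the given point,
\[
\xi_n^*(\Omega/\Omega_0)=\sum_jk_j(u,v,c)(\zeta_n-\zeta_0)^j ,
\]
where the smooth functions $k_j$ and their first derivatives obey Cauchy estimates. Multiply by $F_n$, pair with a test function and integrate by parts. The resulting series is dominated by a geometric one, and each term tends to zero. Hence $dv\wedge\xi_n^*\Omega\to0$.

The same holds after a coordinate change $Z\mapsto gZg^*$ with $g\in\mathrm{SL}(2,\C)$ near the identity. The covectors $dv$ obtained in this way span the cotangent space. So $\xi_n^*\Omega\to0$.
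\end{proof}

\section{Analytic discs}\label{sdiscs}

We now fill the circles $\La_w$ with holomorphic discs. The side of $Q$ on which these lie is determined by the open set
\[
W=\{x\in\PP^3\mid x^\perp\cap\La=\emptyset\}\ \subset\ D^+\cup D^- .
\]
At this stage we do not know that $W$ is non-empty.

\begin{lem}\label{lW}
The set $W$ does not meet both $D^+$ and $D^-$. Its closure does not meet $Q\setminus\La$.
\end{lem}

\begin{proof}
Write the Hermitian form as $|x_+|^2-|x_-|^2$ with $x_\pm\in\C^2$, so that $Q=(S^3\times S^3)/S^1$. The sphere $\La$ lifts to $S^3\times S^3$, uniquely up to homotopy. Let $d_\pm$ be the degrees of $x_\pm$ on the lift. They do not change if $\La$ is moved by the connected group $G$.

Each point of $Q$ lies on exactly one of the lines $x_+=Zx_-$ with $Z\in\mathrm{SU}(2)$. Identifying $S^3$ with $\mathrm{SU}(2)$, it is given by $Z=x_+x_-^{-1}$. By Lemma \ref{lxi} this defines a homeomorphism $\La\to\mathrm{SU}(2)$. So $d_+-d_-=\pm1$. If $W$ contains a negative point, we move it to $(0,(1,0))$. Then the first coordinate of $x_-$ has no zero on $\La$, and $d_-=0$. Similarly, a positive point of $W$ forces $d_+=0$. This proves the first statement.

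Let $w\in Q\setminus\La$, and choose Minkowski coordinates in which $w=w_0$. On the small disc $\{(0,c,\zeta(0,c))\mid|c|\le\varepsilon\}\subset\La$ we have $\la\cdot,w\ra=ic$. So for all $x$ near $w$, the function $\la\cdot,x\ra$ has winding number one on the boundary of the disc. It therefore has a zero on $\La$.
\end{proof}

We fix the sign of the Hermitian form so that $W\subset D^-$.

Let $e\in\La$. The affine chart $\PP^3\setminus e^\perp$ contains $\La\setminus\{e\}$. It has coordinates $(z_1,z_2,t)$ in which the Hermitian form is $|z_2|^2-|z_1|^2-\mathrm{Im}\,t$. For $w=(z^w,t^w)\in Q\setminus e^\perp$, the plane $w^\perp$ has the equation
\[
t=\alpha+\beta_1z_1+\beta_2z_2,\qquad(\alpha,\beta_1,\beta_2)=(\bar t^w,-2i\bar z_1^w,2i\bar z_2^w).
\]
We use $z=(z_1,z_2)$ as coordinates on it. The line $z=z^w+\tau(1,s)$, $\tau\in\C$, lies in $Q$ if $|s|=1$, and it is negative semi-definite if $|s|\le1$. For $|s|=1$, let $\tau=\psi_w(s)$ be its point of intersection with $\La$. This value is finite, since the line does not contain $e$. The function $\psi_w(s)$ is continuous in $(w,s)$. It vanishes identically if $w\in\La$, and nowhere otherwise.

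\begin{lem}\label{lmoment}
For all $w\in Q\setminus e^\perp$ and all integers $j,k\ge0$,
\[
\oint_{|s|=1}\psi_w(s)^{j+k+2}s^k\,ds=0 .
\]
\end{lem}

\begin{proof}
For a polynomial $P(z)$ put
\[
f(w)=\oint_{|s|=1}\Big(\int_0^{\psi_w(s)}P\big(z^w+\tau(1,s)\big)\,\tau\,d\tau\Big)ds .
\]
We must show that $f=0$ for every $P$. The function $f$ is continuous and vanishes on $\La\setminus\{e\}$.

Approximate $\xi$ by smooth sections $\xi_n$ and define $f_n$ in the same way. Then $f_n\to f$ locally uniformly. Let $\sigma$ be a polynomial one-form with $d\sigma=P\,dz_1\wedge dz_2$. By Stokes' theorem, $f_n(w)$ is the integral of $\xi_n^*\sigma$ over the circle of lines through $w$. This is a fibre integral for the projection $(l,w)\mapsto w$ of the manifold $\{(l,w)\mid w\in l\}$.

On this manifold $\xi_n(l)\in w^\perp$, so the coordinates $(z,t)$ of $\xi_n(l)$ satisfy $\alpha=t-\beta_1z_1-\beta_2z_2$. With $\Xi=d\alpha\wedge d\beta_1\wedge d\beta_2$ it follows that
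\[
\xi_n^*d\sigma\wedge\Xi=\xi_n^*(P\,dz_1\wedge dz_2\wedge dt)\wedge d\beta_1\wedge d\beta_2 .
\]
The right-hand side tends to zero by Proposition \ref{pkerr}, as $(l,w)\mapsto l$ is a submersion. Integrating over the fibres, we obtain $d(f\,\Xi)=0$ in the sense of distributions. In other words, $\bar f$ is a CR function on $Q\setminus e^\perp$.

The Levi form of $Q$ has eigenvalues of both signs. By Lewy's extension theorem \cite[Chapters 14--15]{Bo}, $\bar f$ extends holomorphically to a full neighbourhood of each point. By Lemma \ref{lunique} it vanishes near $\La\setminus\{e\}$. Since $Q\setminus e^\perp$ is connected, $f=0$.
\end{proof}

\begin{prop}\label{pdiscs}
The set $W$ is non-empty. Each $\psi_w$ extends to a continuous function on $|s|\le1$ which is holomorphic for $|s|<1$. The resulting disc $s\mapsto z^w+\psi_w(s)(1,s)$ in $w^\perp$ does not meet $x^\perp$ for any $x\in W$.
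\end{prop}

\begin{proof}
We may assume $w\notin\La$. Let $H$ be the polynomial hull of the circle $\La_w$ in $w^\perp\setminus e^\perp=\C^2$. We use the Oka--Weil theorem \cite{St}: a function holomorphic near $H$ is a uniform limit of polynomials on $H$. In particular, the maximum of its modulus on $H$ is attained on $\La_w$. We first show that
\begin{equation}\label{hull}
H\subset\La_w\cup W .
\end{equation}

For $e'\in\La\setminus\La_w$, the affine function $h=\la\cdot,e'\ra/\la\cdot,e\ra$ has no zero on $\La_w$. Consider the set of those $e'$ for which it has no zero on $H$. This set is open and contains $e$. It is also closed in $\La\setminus\La_w$, because its members satisfy $\min_H|h|=\min_{\La_w}|h|$. The complement of a circle in $S^3$ is connected. Hence $x^\perp\cap\La\subset\La_w$ for every $x\in H$.

Suppose that $x\in H$ is neither $w$ nor a point of $W$. Then $x$ is orthogonal to $w$ and to some $e'\in\La_w$. So it lies on the line $l\subset Q$ through $w$ and $e'$. Now $x^\perp\cap\La\subset x^\perp\cap w^\perp=l$, so $x^\perp\cap\La$ is a single point. By Lemma \ref{lxi}, $x\in\La$. This shows that $H\subset\La_w\cup W\cup\{w\}$.

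If $w$ belonged to $H$, it would be an isolated point of $H$, by Lemma \ref{lW}. Its characteristic function would then contradict the Oka--Weil theorem. This proves (\ref{hull}).

Put $\tau=z_1-z_1^w$. On $w^\perp$ the Hermitian form is $|z_2-z_2^w|^2-|\tau|^2$. Since $W\subset D^-$ and $w\notin H$, the function $\tau$ has no zero on $H$. So $1/\tau$ and $s=(z_2-z_2^w)/\tau$ are holomorphic near $H$.

By Lemma \ref{lmoment}, the measure $\psi_w^2\,ds$ on $\La_w$ annihilates all polynomials, and hence all functions holomorphic near $H$. Applying it to $s^k/\tau$ gives $\oint\psi_ws^kds=0$ for all $k\ge0$. So $\psi_w$ extends holomorphically. If $W$ were empty, then $H=\La_w$, and we could apply the measure to $1/(s\tau^2)$. This would give $\oint ds/s=0$, which is false.

Finally, let $x\in W$. The function $\la\cdot,x\ra/\la\cdot,e\ra$ has no zero on $\La\setminus\{e\}\cong\R^3$. So its winding number along $\La_w$ is zero, and it has no zero on the disc.
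\end{proof}

\section{Flat cones over closed five-manifolds}

\begin{theo}\label{tsurface}\thmsurface\end{theo}

\begin{proof}
Suppose first that $\G$ is standard. A subgroup of finite index fixes a non-null point $x$, which we may take to be negative. Its attracting fixed points lie in $x^\perp$, so $\La=Q\cap x^\perp$ by Lemma \ref{lxi}. Hence $\G$ fixes $x$. The stabiliser of $x$ acts transitively and properly both on $\AdS$ and on the ball $\Sigma=D^-\cap x^\perp$. So this ball has the required properties.

Now let $\G$ be non-standard. By Lemma \ref{ldense}, the results of the preceding sections apply. Fix $x\in W$.

\begin{lem}\label{lextend}
The map $\xi$ extends to a continuous equivariant map $\overline\cD\to\PP^3\setminus x^\perp$ which is holomorphic on $\cD$ and satisfies $\xi(l)\in l$.
\end{lem}

\begin{proof}
Use the coordinates $x_\pm$ of Lemma \ref{lW} and the lines $x_+=Zx_-$. They identify $\overline\cD$ with the matrix ball $\|Z\|\le1$, and $\Ein$ with its Shilov boundary $\mathrm U(2)$. Normalise $\xi$ by $\la\xi,x\ra=1$. It becomes a continuous function $\mathrm U(2)\to\C^4$.

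For $k,k'\in\mathrm U(2)$, the disc $\{k\,\mathrm{diag}(s,1)\,k'\mid|s|\le1\}$ consists of the negative semi-definite lines through a point $w\in Q$. By Proposition \ref{pdiscs}, applied with any $e\in\La\setminus w^\perp$, the function $\xi$ extends holomorphically from the boundary circle to this disc.

The continuous functions on $\mathrm U(2)$ which extend to all these discs form a closed bi-invariant space. By the Peter--Weyl theorem, it is the closed span of the matrix coefficients of those irreducible representations $\rho$ for which $\rho(\mathrm{diag}(s,1))$ is polynomial in $s$. These are the polynomial representations. So $\xi$ is a uniform limit on $\mathrm U(2)$ of polynomials in $Z$. By the maximum principle, these converge on $\overline\cD$. The normalisation, the relation $\xi(l)\in l$ and equivariance are holomorphic identities. They hold on the Shilov boundary, and hence everywhere.
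\end{proof}

\begin{lem}\label{lconst}
If $l,l'\in\cD$ and $\xi(l)\in l'$, then $\xi(l')=\xi(l)$.
\end{lem}

\begin{proof}
Use Minkowski coordinates in which the coordinate $\zeta$ of $\xi$ is finite at $l$ and at some Hermitian matrix. Near that matrix, apply Proposition \ref{pkerr} to $\zeta_n(Z)=\zeta(Z+\frac in\mathrm{Id})$. By (\ref{pull0}), $F_n\to0$ and $F'_n\to0$. So the holomorphic functions
\[
\frac{\p\zeta}{\p Z_{12}}-\zeta\frac{\p\zeta}{\p Z_{11}},\qquad\frac{\p\zeta}{\p Z_{22}}-\zeta\frac{\p\zeta}{\p Z_{21}}
\]
have distributional boundary value zero on an open set of Hermitian matrices. By boundary uniqueness in a wedge and analytic continuation, they vanish on $\cD$ wherever $\zeta$ is finite.

Put $\zeta_0=\zeta(l)$. The negative lines through $\xi(l)$ form a two-dimensional ball. It is tangent to the vector fields $V_j=\p/\p Z_{j2}-\zeta_0\,\p/\p Z_{j1}$, $j=1,2$. We have
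\[
V_j(\zeta-\zeta_0)=(\zeta-\zeta_0)\frac{\p\zeta}{\p Z_{j1}} .
\]
These are linear differential equations for $\zeta-\zeta_0$, which vanishes at $l$. So $\xi=\xi(l)$ near $l$ in the ball, and hence on the whole ball.
\end{proof}

Put $\Sigma=\xi(\cD)\subset D^-$. It is $\G$-invariant and bounded in the chart $\PP^3\setminus x^\perp$. By Lemma \ref{lconst}, it meets each negative line $l$ exactly in $\xi(l)$. Near any of its points, a negative line is a leaf of a holomorphic foliation by negative lines. With respect to this foliation, $\Sigma$ is the image of a holomorphic section. Hence $\Sigma$ is a smooth surface, closed in $D^-$ and transverse to all negative lines.

Let $l$ be a tangent line of $\Sigma$ whose signature is not $(1,1)$. It is not negative, so it is degenerate. Thus it is a limit of negative lines, and $l\cap D^-\cong\C$. If the point of tangency were isolated in $l\cap\Sigma$, nearby negative lines would meet $\Sigma$ with total multiplicity at least two. So $l\cap D^-\subset\Sigma$, which contradicts Liouville's theorem. Therefore all tangent lines have signature $(1,1)$.

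As in Section \ref{ssurf}, we now have an equivariant map $\Sigma\to\cD$ which sends a point to the line $\PP(L\oplus N)$. It is a right inverse of $\xi$. So $\Sigma$ is a retract of $\cD$ and is contractible, and $\G$ acts on it freely and properly. The four-manifold $\G\backslash\Sigma$ is compact, since $H_4(\G;\R)\neq0$.
\end{proof}

\begin{theo}\label{tclass}\thmclass\end{theo}

\begin{proof}
By Theorem \ref{tsurface}, $Y=\G\backslash\Sigma$ is a space-like surface with monodromy group $\G$. In particular it is projective. Its fundamental group is infinite. Every holomorphic map $\C\to Y$ is constant, because $\Sigma$ is bounded. By the Enriques classification, $Y$ is of general type. As it contains no rational curves, $K$ is ample.

If $\G$ is standard, then $\Sigma$ is a ball and $S=0$. Otherwise $S\neq0$, since $\G$ preserves no plane in $\PP^3$. We check that $(Y,B,S)$ is then extremal. By (\ref{chern}),
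\[
(3B-K)^2=8(3c_2-c_1^2),\qquad K\cdot(3B-K)=4K\cdot\nu>0 .
\]
The K\"ahler--Einstein metric of $Y$ has holonomy $\mathrm U(2)$. Indeed, otherwise $Y$ would be covered by the bidisc, and $\G$ would not be word hyperbolic. So $\mathrm{Sym}^2T^*Y$ is an irreducible Hermite--Einstein bundle, and hence stable, of slope $K^2$. Since $S$ is a non-zero map from $B$ to this bundle, $K\cdot B<K^2$. Thus the triple is extremal.

By (\ref{frame}), the metric of $L^{-1}\otimes(L\oplus E\oplus N)$ solves Simpson's equation for the stable system $\mathcal E$ of this triple. The solution is unique up to scale \cite{Si}. So $\G$ is, up to conjugation, the group given by Theorem \ref{tconverse}. That theorem also provides the converse. In both cases the fibration is given by Lemma \ref{lbound} and Proposition \ref{pfibration}.
\end{proof}

\begin{cor}\label{call}\leavevmode\corall\end{cor}

\begin{proof}
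Statement (i) is contained in Theorem \ref{tclass}. For ball quotients $c_1^2=3c_2$. Together with Lemma \ref{lgeography} this gives (ii).

A group as in (iii) has virtual cohomological dimension four, so it acts cocompactly \cite[Corollary 5.5]{Ko}. It has a uniform subgroup of finite index which is isomorphic to the fundamental group of a ball quotient. This subgroup is standard by (ii), so it is not Zariski dense.

For (iv), note that $\ell\nu\ge0$ and $\nu^2\ge0$. By Proposition \ref{pfibration},
\[
c_2=3\ell^2-2\ell\nu+\nu^2\le3(\ell^2+\nu^2)\le\mathrm{const}\cdot V .
\]
Also $c_1^2\le3c_2$. Surfaces with ample canonical bundle and bounded Chern numbers form finitely many deformation classes \cite{Gi}.
\end{proof}

\begin{thebibliography}{ACGL}
\small
\bibitem[ACGL]{ACGL} D.~V. Alekseevsky, V. Cort\'es, A.~S. Galaev, T. Leistner, Cones over pseudo-Riemannian manifolds and their holonomy, \emph{J. Reine Angew. Math.} 635 (2009), 23--69.
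\bibitem[AL]{AL} D. Alessandrini, Q. Li, AdS 3-manifolds and Higgs bundles, \emph{Proc. Amer. Math. Soc.} 146 (2018).
\bibitem[BBD+]{BBD} T. Barbot, F. Bonsante, J. Danciger, W.~M. Goldman, F. Gu\'eritaud, F. Kassel, K. Krasnov, J.-M. Schlenker, A. Zeghib, Some open questions on anti-de Sitter geometry, arXiv:1205.6103.
\bibitem[BL]{BL} Y. Benoist, F. Labourie, Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables, \emph{Invent. Math.} 111 (1993).
\bibitem[BM]{BM} M. Bestvina, G. Mess, The boundary of negatively curved groups, \emph{J. Amer. Math. Soc.} 4 (1991).
\bibitem[Bo]{Bo} A. Boggess, \emph{CR manifolds and the tangential Cauchy--Riemann complex}, CRC Press, 1991.
\bibitem[BPS]{BPS} J. Bochi, R. Potrie, A. Sambarino, Anosov representations and dominated splittings, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem[DH]{DH} P. Dolbeault, G. Henkin, Cha\^{\i}nes holomorphes de bord donn\'e dans $\C\PP^n$, \emph{Bull. Soc. Math. France} 125 (1997).
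\bibitem[DL]{DL} A.~J. Di Scala, T. Leistner, Connected subgroups of $\mathrm{SO}(2,n)$ acting irreducibly on $\R^{2,n}$, \emph{Israel J. Math.} 182 (2011).
\bibitem[Ga]{Ga} S. Gallot, \'Equations diff\'erentielles caract\'eristiques de la sph\`ere, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979).
\bibitem[Gi]{Gi} D. Gieseker, Global moduli for surfaces of general type, \emph{Invent. Math.} 43 (1977).
\bibitem[GK]{GK} F. Gu\'eritaud, F. Kassel, Maximally stretched laminations on geometrically finite hyperbolic manifolds, \emph{Geom. Topol.} 21 (2017).
\bibitem[Go]{Go} S. Gou\"ezel, Local limit theorem for symmetric random walks in Gromov-hyperbolic groups, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem[HL]{HL} F.~R. Harvey, H.~B. Lawson, On boundaries of complex analytic varieties I, \emph{Ann. of Math.} 102 (1975).
\bibitem[HV]{HV} R.-P. Holzapfel, N. Vladov, Quadric-line configurations degenerating plane Picard Einstein metrics I--II, preprint, Humboldt-Universit\"at zu Berlin, 2000.
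\bibitem[Kl]{Kl} B. Klingler, Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante, \emph{Math. Ann.} 306 (1996).
\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings, \emph{Geom. Topol.} 22 (2018).
\bibitem[KMT]{KMT} F. Kassel, Y. Morita, N. Tholozan, Compact quotients of homogeneous spaces and homotopy theory of sphere bundles, arXiv:2601.05857.
\bibitem[Ko]{Ko} T. Kobayashi, Proper action on a homogeneous space of reductive type, \emph{Math. Ann.} 285 (1989).
\bibitem[KR]{KR} R.~S. Kulkarni, F. Raymond, 3-dimensional Lorentz space-forms and Seifert fiber spaces, \emph{J. Differential Geom.} 21 (1985).
\bibitem[KT]{KT} F. Kassel, N. Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces, arXiv:2410.08179.
\bibitem[Ku]{Ku} R.~S. Kulkarni, Proper actions and pseudo-Riemannian space forms, \emph{Adv. Math.} 40 (1981).
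\bibitem[MM]{MM} V.~S. Matveev, P. Mounoud, Gallot--Tanno theorem for closed incomplete pseudo-Riemannian manifolds and applications, \emph{Ann. Global Anal. Geom.} 38 (2010).
\bibitem[Na]{Na} I. Naruki, Some invariants for conics and their applications, \emph{Publ. Res. Inst. Math. Sci.} 19 (1983).
\bibitem[Pe]{Pe} R. Penrose, Twistor algebra, \emph{J. Math. Phys.} 8 (1967).
\bibitem[PSW]{PSW} M.~B. Pozzetti, A. Sambarino, A. Wienhard, Anosov representations with Lipschitz limit set, \emph{Geom. Topol.} 27 (2023).
\bibitem[Ru]{Ru} M. Rumin, Formes diff\'erentielles sur les vari\'et\'es de contact, \emph{J. Differential Geom.} 39 (1994).
\bibitem[Si]{Si} C.~T. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, \emph{J. Amer. Math. Soc.} 1 (1988).
\bibitem[SST]{SST} A. Seppi, G. Smith, J. Toulisse, On complete maximal submanifolds in pseudo-hyperbolic space, preprint, 2023.
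\bibitem[St]{St} E.~L. Stout, \emph{Polynomial convexity}, Birkh\"auser, 2007.
\bibitem[SY]{SY} T. Sasaki, M. Yoshida, Linear differential equations in two variables of rank four I, II, \emph{Math. Ann.} 282 (1988).
\bibitem[Ya]{Ya} S.-T. Yau, Calabi's conjecture and some new results in algebraic geometry, \emph{Proc. Nat. Acad. Sci. USA} 74 (1977).
\bibitem[Ze]{Ze} A. Zeghib, On closed anti de Sitter spacetimes, \emph{Math. Ann.} 310 (1998).
\end{thebibliography}

\end{document}
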